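\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[headings]{fullpage}

\title[Stretching factors and convex cocompactness]{Generic stretching factors, convex cocompactness and hyperbolic extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\cvn}{\mathrm{cv}_N}
\newcommand{\cvv}{\mathrm{cv}_N^1}
\newcommand{\CVN}{\mathrm{CV}_N}
\newcommand{\CVNbar}{\overline{\mathrm{CV}}_N}
\newcommand{\FF}{\mathcal F_N}
\newcommand{\W}{\mathcal W}
\def\phi{\varphi}

\begin{document}

\begin{abstract}
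We prove that a finitely generated subgroup of $\Out(F_N)$ quasi-isometrically embeds in the free factor graph if and only if its elements of infinite order are fully irreducible and its generic stretching factors grow exponentially. We deduce the converse of the Dowdall--Taylor theorem on hyperbolic extensions of $F_N$ for all purely fully irreducible subgroups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_N$ be the free group of rank $N\ge 3$, with a fixed free basis $A$. The preimage $E_\Gamma\le\Aut(F_N)$ of a subgroup $\Gamma\le\Out(F_N)$ is an extension
\[
1\to F_N\to E_\Gamma\to\Gamma\to 1.
\]
An element of $\Out(F_N)$ is \emph{atoroidal} if no positive power of it fixes a non-trivial conjugacy class. It is \emph{fully irreducible} if no positive power fixes the conjugacy class of a non-trivial proper free factor. We call $\Gamma$ \emph{purely} atoroidal, or \emph{purely} fully irreducible, if all its elements of infinite order have that property. A finitely generated $\Gamma$ is \emph{convex cocompact} if an orbit map from $\Gamma$ to the free factor graph $\FF$ is a quasi-isometric embedding.

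The terminology comes from mapping class groups. For a closed surface, Farb and Mosher \cite{FaMo} proved that hyperbolicity of the surface group extension forces the subgroup to be convex cocompact, and Hamenst\"adt \cite{Ha05} proved the reverse implication. Bestvina, Bromberg, Kent and Leininger \cite{BBKL} then showed that the convex cocompact subgroups are exactly the undistorted purely pseudo-Anosov ones.

For free groups, Dowdall and Taylor \cite[Theorem 1.1]{DT1} proved that $E_\Gamma$ is hyperbolic whenever $\Gamma$ is purely atoroidal and convex cocompact. The literal converse is false. A reducible atoroidal automorphism has a hyperbolic mapping torus by Brinkmann's theorem \cite{Br}, and it has bounded orbits in $\FF$. In \cite[Section 1]{DT3} Dowdall and Taylor asked for a natural characterization of the hyperbolic extensions that do come from convex cocompact subgroups. They gave a geometric one in \cite{DT2}, which requires a uniform bound on the ``widths'' in $E_\Gamma$ of all elements of all proper free factors. Other criteria for convex cocompactness require an orbit in Outer space to be quasi-isometrically embedded and, in addition, strongly contracting \cite{DT3} or Morse \cite{HH}. To our knowledge it has remained open whether reducible elements are the only obstruction to the converse. We show that they are (see Section~\ref{sec:cc}):

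\begin{thm}\label{thm:ext}
Let $N\ge3$ and let $\Gamma\le\Out(F_N)$ be such that $E_\Gamma$ is hyperbolic. Then $\Gamma$ is convex cocompact if and only if it is purely fully irreducible.

Consequently, for a finitely generated purely fully irreducible $\Gamma\le \Out(F_N)$, the group $E_\Gamma$ is hyperbolic if and only if $\Gamma$ is purely atoroidal and convex cocompact.
\end{thm}

Hyperbolicity of $E_\Gamma$ enters the proof only through the growth of stretching factors. Write $||w||_A$ for the cyclically reduced length of $w\in F_N$. The \emph{extremal stretching factor} of $\phi\in\Out(F_N)$ is $\Lambda_A(\phi)=\sup_{w\ne1}||\phi(w)||_A/||w||_A$. The \emph{generic stretching factor} $\lambda_A(\phi)$, introduced in \cite{KKS}, is the almost sure limit of the same ratio along a random reduced word. Kapovich and Lustig \cite[Theorem 1.6]{KL} proved that there is $\rho_N>0$ with
\[
\rho_N\,\Lambda_A(\phi)\le\lambda_A(\phi)\le\Lambda_A(\phi)\quad\text{for all }\phi\in\Out(F_N).\tag{$\dag$}
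\]

Our main result, in which $|\gamma|$ denotes word length in $\Gamma$, is:

\begin{thm}\label{thm:main}
Let $N\ge3$ and let $\Gamma\le\Out(F_N)$ be finitely generated. The following are equivalent:
\begin{enumerate}
\item $\Gamma$ is convex cocompact.
\item $\Gamma$ is purely fully irreducible, and an orbit map to Outer space is a quasi-isometric embedding for the Lipschitz metric.
\item $\Gamma$ is purely fully irreducible, and there is $c>0$ such that $\lambda_A(\gamma)\ge e^{c|\gamma|}$ for all but finitely many $\gamma\in\Gamma$.
\end{enumerate}
\end{thm}

Thus the contraction and Morse hypotheses in \cite{DT3,HH} can be replaced by a condition on individual elements. The group $\Gamma$ is not assumed to be hyperbolic. Theorem~\ref{thm:main} is a free group counterpart of \cite{BBKL} with distortion measured in Outer space. We do not prove the version in which distortion is measured in $\Out(F_N)$; see Problem~\ref{prob:word}.

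For hyperbolic $\Gamma$ the criterion can be stated in terms of conjugacy invariants. Let $\lambda(\gamma)$ be the algebraic stretching factor of $\gamma$, and let $|\gamma|_\infty=\lim_n|\gamma^n|/n$.

\begin{cor}\label{cor:alg}
A word-hyperbolic subgroup $\Gamma\le\Out(F_N)$ is convex cocompact if and only if it is purely fully irreducible and there is $c>0$ with $\log\lambda(\gamma)\ge c|\gamma|_\infty$ for all $\gamma\in\Gamma$.
\end{cor}

Theorem~\ref{thm:main} comes from a dichotomy for sets of words, Theorem~\ref{thm:dich}, which also applies to a single path. Thick Teichm\"uller geodesics project to quasi-geodesics in the curve graph, whereas thick geodesics in Outer space may have bounded image in $\FF$; see \cite[Section 1]{DT3}. The next statement identifies the extra condition that is needed. The \emph{covolume} of a free factor $H$ in a tree $T$ is the volume of the quotient by $H$ of the minimal $H$-invariant subtree.

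\begin{cor}\label{cor:path}
Let $(T_i)_{i\in\Z}$ be a quasi-geodesic in the $\varepsilon$-thick part of Outer space. Its projection to $\FF$ is a parametrized quasi-geodesic if and only if for every $V$ there is $n$ such that no non-trivial proper free factor has covolume at most $V$ in two trees $T_i,T_j$ with $|i-j|\ge n$.
\end{cor}

The proof uses two ideas. The first, which has a parallel in $(\dag)$, is that one sufficiently generic test object computes an extremal quantity up to a uniform factor. In \cite{KL} that object is a current of full support. Here it is a primitive conjugacy class that is far away in $\FF$. Such a class contains every short subword of every nearby class, after the subword is cut into a bounded number of parts (Lemma~\ref{lem:cut}). It therefore computes the largest overlap of any nearby class with a given word (Proposition~\ref{prop:overlap}). This step rests on the analysis of folding paths by Bestvina and Feighn \cite{BF}, and it takes the place of the bounded geodesic image theorem of Masur and Minsky \cite{MM}. Playing such a contraction against linear progress is also the strategy of \cite{BBKL}.

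The second idea is to move everything to the base point by equivariance, and then to use compactness of the closure of Outer space to turn qualitative facts about boundary trees into uniform estimates. We apply it to invariant measures. The facts that we need are due to Reynolds \cite{Re}, Bestvina--Reynolds \cite{BR} and Hamenst\"adt \cite{Ha12}. Our way of extracting a free factor from a measure follows Horbez \cite{Ho}.

\section{Preliminaries}

\subsection{Outer space and stretching factors}

Let $\cvn$ be the space of free minimal isometric actions of $F_N$ on simplicial metric trees. For $T\in\cvn$ we write $||w||_T$ for translation length and $\vol(T)$ for the volume of $T/F_N$. Unless the graph has been subdivided, its vertices have degree at least three, so it has at most $2N-2$ vertices and $3N-3$ edges. The trees of volume one form $\cvv$. The projectivization $\CVN$ is open in its compact metrizable closure $\CVNbar$, and we put $\partial\CVN=\CVNbar\smallsetminus\CVN$. We use the left action given by $||w||_{\phi T}=||\phi^{-1}(w)||_T$. It is properly discontinuous on $\CVN$ and cocompact on each thick part.

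For $T,S\in\cvv$ the Lipschitz distance is $d_L(T,S)=\log\sup_{w\ne1}||w||_S/||w||_T$. If $T_A\in\cvv$ is the rescaled Cayley tree of $A$, then
\[
\log\Lambda_A(\phi)=d_L(\phi T_A,T_A)=d_L(T_A,\phi^{-1}T_A).
\]
A sequence $(T_i)$ is a \emph{quasi-geodesic} if for some $K$ we have $|i-j|/K-K\le d_L(T_i,T_j)\le K|i-j|+K$ for all $i,j$.

Let $P$ be the finite set of conjugacy classes of the primitive elements $a$ and $ab^{\pm1}$, where $a,b\in A$ are distinct. The supremum defining $\Lambda_A$ is attained on a word of length at most two \cite{FM}. Hence
\begin{equation}\label{eq:cand}
\max_{p\in P}||\phi(p)||_A\ge\Lambda_A(\phi).
\end{equation}

\subsection{The free factor graph}

The vertices of $\FF$ are the conjugacy classes of non-trivial proper free factors, and edges correspond to proper inclusions. This graph is Gromov hyperbolic \cite{BF}. We denote its metric by $d$ and a geodesic from $x$ to $y$ by $[x,y]$. A primitive conjugacy class is regarded as a vertex, and we fix a base vertex $o\in A$.

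For $T\in\cvn$ let $\pi(T)$ be the class of some embedded loop in $T/F_N$. We omit $\pi$ inside $d(\cdot,\cdot)$. By \cite[Section 3]{BF} the map $\pi:(\cvv,d_L)\to\FF$ is coarsely Lipschitz, and there is $C_1=C_1(N)$ such that every primitive class $z$ satisfies
\begin{equation}\label{eq:short}
d(z,T)\le C_1\left(\frac{||z||_T}{\vol(T)}+1\right).
\end{equation}
Moreover $d(z,T)\le C_1$ if the immersed loop representing $z$ misses an edge of $T/F_N$.

\subsection{Folding paths}\label{sec:fold}

We use the greedy folding paths of \cite[Section 2]{BF}, without rescaling. Let $f:T_0\to S$ be an equivariant map between points of $\cvn$ that is isometric on edges. A turn is \emph{illegal} if its two directions have the same image, and a path is \emph{legal} if it takes no illegal turn. Assume that there is a legal turn at every vertex. Folding all illegal turns at unit speed produces a \emph{folding path} $(T_t)_{0\le t\le\tau}$ with $T_\tau=S$. It comes with compatible $1$-Lipschitz maps $T_s\to T_t$ for $s\le t$. Legality in $T_t$ refers to the map $f_t:T_t\to S$. Legal paths are mapped isometrically to legal paths.

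Put $V(t)=\vol(T_t)$. There are fewer than $6N$ directions at the vertices of $T_t/F_N$, so
\begin{equation}\label{eq:vol}
t-s\le V(s)-V(t)\le 6N(t-s)\qquad(s\le t).
\end{equation}
By bounded cancellation \cite[Lemma 3.1]{BFH}, $f_t$ maps each line of $T_t$ into the $V(t)$-neighborhood of the line of $S$ with the same ends.

We recall how the axis $X_t\subseteq T_t$ of a fixed element evolves; compare \cite[Section 4]{BF}. Its illegal turns cut it into maximal legal segments. Each of these is worn away at unit speed from both ends, and nothing else cancels. At finitely many times the number of illegal turns per period drops. This happens when an illegal turn becomes legal, or when a legal segment disappears and the turns at its ends merge. So $X_t$ is obtained from $X_s$ by deleting disjoint intervals and joining up the rest, which we say \emph{survives}. Every illegal turn descends from an illegal turn at each earlier time. We therefore have, for $s<t$:
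\begin{enumerate}
\item[(S1)] The surviving part of a legal segment of $X_s$ is a subsegment, possibly empty, obtained by removing length at most $t-s$ from each end.
\item[(S2)] The illegal turns of $X_t$ correspond to distinct deleted intervals of $X_s$, each of length at least $2(t-s)$.
\end{enumerate}

\begin{lem}\label{lem:exist}
For every primitive class $z$ and every $S\in\cvn$ there is a folding path ending at $S$ such that $T_0/F_N$ is a rose, $z$ is one of its petals, and the axes of $z$ are legal.
\end{lem}

\begin{proof}
Take the rose of a basis containing a representative of $z$. Send its vertex to a point on the immersed loop of $z$ in $S/F_N$ and the petal $z$ around that loop. Send the other petals to the reduced based loops that represent them, and pull back the metric. The two ends of the petal $z$ form a legal turn.
\end{proof}

We call such a path \emph{adapted} to $z$.

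\begin{prop}[\cite{BF}]\label{prop:BF}
There are constants $I,C_2$, depending only on $N$, such that every folding path adapted to $z$ and ending at $S$ has the following properties.
\begin{enumerate}
\item Every $\pi(T_t)$ lies within $C_2$ of any geodesic $[z,\pi(S)]$.
\item Let $z'$ be primitive. If an axis of $z'$ in $T_t$ contains a segment of length $I\,V(t)$ with no legal subsegment of length $3V(t)$, then $d(z,T_t)\le C_2\,d(z,z')+C_2$.
\end{enumerate}
\end{prop}

Part (1) holds because folding paths project to uniform reparametrized quasi-geodesics. Part (2) is a case of the results on left and right projections in \cite[Section 6]{BF}. In the notation used there, $\mathrm{left}(z)=0$ since $z$ is legal, and the hypothesis gives $t\le\mathrm{right}(z')$. The map $z'\mapsto\pi(T_{\mathrm{left}(z')})$ is coarsely Lipschitz, and $d(T_{\mathrm{left}(z')},T_{\mathrm{right}(z')})$ is uniformly bounded. Together with the quasi-geodesic property, this gives (2). We take $I$ to be an integer.

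\subsection{Boundary trees}

A tree in $\partial\CVN$ is \emph{arational} if every non-trivial proper free factor acts freely and discretely on its minimal subtree.

\begin{prop}\label{prop:bdry}
\begin{enumerate}
\item \cite{BR,Ha12} If a sequence in $\CVN$ converges to an arational tree, then its projection converges to a point of $\partial\FF$. In particular the projection is unbounded.
\item \cite{Re,Ho} The non-arational trees form a Borel subset of $\partial\CVN$. On this subset there is an $\Out(F_N)$-equivariant measurable map $\Theta$ whose values are non-empty finite sets of vertices of $\FF$.
\end{enumerate}
\end{prop}

\section{Distant primitive classes and extremal overlaps}

In both results of this section the first constant depends only on $N$, and in particular not on $r$. This independence is what Section~\ref{sec:dens} uses.

\begin{lem}\label{lem:cut}
There is an integer $B=B(N)$ such that for all $r,M\ge1$ there is $D$ with the following property. Let $S\in\cvv$, and let $z,z'$ be primitive classes with $d(z,z')\le r$ and $d(z,S)\ge D$. Then every segment of length at most $M$ in an axis of $z'$ in $S$ is a union of at most $B$ segments, each of which lies in an axis of $z$.
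\end{lem}

Here an axis of a conjugacy class means the axis of one of its elements.

\begin{proof}
Let $(T_u)_{0\le u\le\tau}$ be a folding path adapted to $z$ and ending at $S$. Let $\sigma(u)$ be the length of a shortest essential loop in $T_u/F_N$; it is a continuous function of $u$. Such a loop is embedded, hence primitive, and it has length at most $\sigma(u)$ in every later tree. Applying \eqref{eq:short} twice gives
\begin{equation}\label{eq:sys}
d(T_u,T_v)\le C_1\left(\frac{\sigma(u)}{V(v)}+3\right)\qquad(u\le v).
\end{equation}
We have $d(z,T_0)\le2C_1$ and $V(\tau)=1$. So \eqref{eq:sys} forces $\sigma(0)>2M$ when $D$ is large. Since $\sigma(\tau)\le1$, there is $t$ with $\sigma(t)=2M$. Let $s\le t$ be the first time with $V(s)\le2V(t)$. By \eqref{eq:sys},
\[
d(T_t,S)\le C_1(2M+3),\qquad d(T_s,T_t)\le5C_1.
\]
Thus $T_s$ and $T_t$ are both at distance at least $D-C_1(2M+8)$ from $z$. Taking $D$ large in terms of $r$ and $M$, we obtain:
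\begin{enumerate}
\item[(i)] $s>0$, so that $V(s)=2V(t)$;
\item[(ii)] the loop $z$ crosses every edge of $T_t/F_N$;
\item[(iii)] every segment of length $I\,V(s)$ in an axis of $z'$ in $T_s$ contains a legal segment of length $3V(s)$.
\end{enumerate}
The last assertion follows from Proposition~\ref{prop:BF}(2).

Let $J$ be a segment of length at most $M$ in an axis $X_\tau$ of $z'$. For $u=s,t$ let $J_u$ be the smallest segment of $X_u$ containing the surviving intervals that make up $J$. Suppose that $J_s$ contains a legal segment of length $3V(s)$. By \eqref{eq:vol} we have $\tau-s\le V(s)$, so by (S1) a part of length at least $V(s)$ survives in $J$. This is impossible, because $V(s)\ge\sigma(t)>M$. Hence (iii) shows that $J_s$ has length less than $I\,V(s)$.

By (S2), \eqref{eq:vol} and (i), the illegal turns in the interior of $J_t$ correspond to disjoint intervals in $J_s$, each of length at least
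\[
2(t-s)\ge\frac{V(s)-V(t)}{3N}=\frac{V(s)}{6N}.
\]
So there are at most $6NI$ such turns. By (S1), $J$ is the union of the isometric images of at most $6NI+1$ legal segments of $T_t$.

Each of these segments has length at most $M<\sigma(t)$. It therefore embeds in $T_t/F_N$, and the vertices cut it into at most $2N-1$ parts, each contained in an edge. By (ii) every part lies in an axis of $z$ in $T_t$. That axis is legal, so $f_t$ maps it onto an axis of $z$ in $S$. The lemma follows with $B=(6NI+1)(2N-1)$.
\end{proof}

\begin{defn}[Overlap]
A \emph{subword} of a non-trivial conjugacy class $z$ is a subword of a cyclically reduced word over $A^{\pm1}$ representing $z$ or $z^{-1}$. In particular its length is at most $||z||_A$. The \emph{overlap} $m(y,z)$ is the largest length of a common subword of $y$ and $z$.
\end{defn}

\begin{prop}\label{prop:overlap}
There is $C_0=C_0(N)\ge1$ such that for every $r\ge1$ there is $D_0$ with the following property. If $y,z$ are primitive classes and $d(z,[o,y])\ge D_0$, then
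\[
1+m(y,z)\ \le\ \max_{d(z,z')\le r}\bigl(1+m(y,z')\bigr)\ \le\ C_0\bigl(1+m(y,z)\bigr),
\]
where the maximum is taken over primitive classes $z'$.
\end{prop}

\begin{proof}
Only the second inequality needs proof. Put $K=3B+2$ and $C_0=3KN$. Fix $z'$ with $d(z,z')\le r$ and put $m'=m(y,z')$. We may assume that $m'>KN$. We take $D_0>r$, so that $z'\ne y^{\pm1}$.

Let $S$ be the Cayley tree of $A$ with edges of length one. Take a folding path adapted to $y$ and ending at $S$. Then $V(0)\ge||y||_A\ge m'$ and $V(\tau)=N$. So there is $t$ for which $V:=V(t)$ equals $m'/K$. By Proposition~\ref{prop:BF}(1) and hyperbolicity, $d(z,T_t)$ is at least $D_0$ minus a constant depending on $N$. We choose $D_0$ so large that Lemma~\ref{lem:cut} applies to the tree $V^{-1}T_t$ with $M=3B$, and that \eqref{eq:short} gives $||z||_{T_t}\ge3V$.

We first pull the overlap back to $T_t$. There are axes $Y$ of $y$ and $Z'$ of $z'$ in $S$ whose intersection is a segment $[q^-,q^+]$ of length at least $m'$. The points $q^\pm$ are the projections to $Y$ of the ends $\eta^\pm$ of $Z'$. Let $Y_t,Z'_t$ be the corresponding axes in $T_t$, and let $p^\pm$ be the projections of $\eta^\pm$ to $Y_t$. The point $p^+$ lies on the three lines joining $\eta^+$ and the two ends of $Y_t$. By bounded cancellation $f_t(p^+)$ is within $V$ of the three corresponding lines in $S$, and hence within $V$ of their common point $q^+$. The same holds for $p^-$ and $q^-$. Consequently $[p^-,p^+]$ has length at least $m'-2V=3BV$. As $p^-\neq p^+$, this segment lies in $Z'_t$ as well as in $Y_t$.

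Apply Lemma~\ref{lem:cut} to a subsegment of length $3BV$. We find a segment $J\subseteq Y_t$ of length $3V$ that lies in the axis of an element $g$ of the class $z$. It is legal because $Y_t$ is. By (S1) and \eqref{eq:vol} its middle third survives in the axis of $g$ in $S$, and its image also lies in $Y$. The translates $g^kJ$ have disjoint interiors and all their middle thirds survive, so $||z||_A\ge V$. Also $||y||_A\ge V$. After discarding partial edges at the two ends we obtain a common subword of $y$ and $z$ of length at least $V-2$. Hence $m'=KV\le K(m(y,z)+2)$, which gives the required bound.
\end{proof}

\section{Exponential stretching and the free factor graph}\label{sec:dens}

For a primitive class $y$ and $\phi\in\Out(F_N)$ put
\[
u_y(\phi)=\log\Bigl(1+\max_{p\in P}m(y,\phi(p))\Bigr).
\]

\begin{lem}\label{lem:lip}
For every $\psi\in\Out(F_N)$ there is $L_\psi$ such that $u_y(\phi\psi)\le u_y(\phi)+L_\psi$ for all $y$ and $\phi$.
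\end{lem}

\begin{proof}
Call a reduced word a \emph{block} if it is a subword of $\phi(p)$ for some $p\in P$. Let $g_1,\dots,g_N$ be the images of the elements of $A$ under a representative of $\phi$, and let $X_1,\dots,X_N$ be their axes in the Cayley tree. If $X_i$ and $X_j$ are disjoint, the bridge between them lies in the axis of $g_ig_j$ and is shorter than $||g_ig_j||_A$. So the label of the bridge is a block.

We claim that there is a vertex $v$ such that, for every $j$, the geodesic from $v$ to $X_j$ is labelled by a block. If the axes intersect pairwise, take a vertex common to all of them. Otherwise we may assume that $X_1\cap X_2=\emptyset$, and we let $v$ be the point of $X_1$ closest to $X_2$. Suppose $v\notin X_j$. If $X_j$ and $X_2$ lie in the same direction from $v$, then the geodesic from $v$ to $X_j$ is the bridge from $X_1$ to $X_j$. If they do not, it is part of the bridge from $X_2$ to $X_j$. This proves the claim.

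After conjugating we may assume that $v=1$. Then each $g_j$ is a product $b_jc_jb_j^{-1}$ of three blocks, with $c_j$ cyclically reduced. Put $k=\max_{p\in P}||\psi(p)||_A$. For $p\in P$ the class $\phi\psi(p)$ is represented by a product of at most $3k$ blocks. Free and cyclic reduction leave a subword of each block. So every subword of $\phi\psi(p)$ is a concatenation, without cancellation, of at most $3k+1$ blocks. If it is also a subword of $y$, then so are these blocks. We may therefore take $L_\psi=\log(3k+1)$.
\end{proof}

Fix a finite set $\Sigma\subseteq\Out(F_N)$. A word $w=s_1\cdots s_n$ in the alphabet $\Sigma$ has length $|w|=n$ and has $n+1$ prefixes, including the empty one. We use the same letter for a word and for its product in $\Out(F_N)$.

\begin{prop}\label{prop:dens}
For every $c>0$ there are $D,\kappa>0$ with the following property. If $w$ is a word over $\Sigma$ with $\Lambda_A(w)\ge e^{c|w|}$, then at least $\kappa|w|$ prefixes $\phi$ of $w$ satisfy $d(\phi o,[o,wo])\le D$.
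\end{prop}

\begin{proof}
Let $n=|w|$ and let $\phi_i$ be the prefix of length $i$. By \eqref{eq:cand} there is $y\in w(P)$ with $||y||_A\ge e^{cn}$. Put $u_i=u_y(\phi_i)$ and $L=\max_{s\in\Sigma}L_s$. Since $m(y,y)=||y||_A$, we have
\[
u_0\le\log3,\qquad u_n\ge cn,\qquad u_{i+1}\le u_i+L.
\]

Choose an integer $k\ge1$ with $\log C_0\le ck/2$. There is $r$, depending only on $k$ and $\Sigma$, that bounds the diameter of $\phi_i(P)\cup\phi_{i+k}(P)$ for every $i$. The classes in $\phi_i(P)$ are uniformly close to $\phi_io$. The geodesics $[o,y]$ and $[o,wo]$ are at uniformly bounded Hausdorff distance. So Proposition~\ref{prop:overlap} provides $D$, independent of $w$, such that
\[
d(\phi_io,[o,wo])>D\quad\Longrightarrow\quad u_{i+k}\le u_i+ck/2\qquad(0\le i\le n-k).
\]

Let $b$ be the number of indices $i$ with $d(\phi_io,[o,wo])\le D$. Cut $[0,n]$ into consecutive intervals of length $k$ and one shorter interval. On the shorter interval, and on at most $b$ of the others, we bound the increase of $u_i$ by $kL$. On each remaining interval the increase is at most $ck/2$. Hence
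\[
cn\le\log3+(b+1)kL+cn/2.
\]
The index $i=0$ shows that $b\ge1$. Therefore $cn/2\le b(\log3+2kL)$, as required.
\end{proof}

\section{Recurrence in the compactified Outer space}

\begin{defn}[Expanding language]
A \emph{language} is a set $\W$ of words over a finite set $\Sigma\subseteq\Out(F_N)$ that is closed under taking subwords. It is \emph{expanding} if there is $c>0$ such that $\lambda_A(w)\ge e^{c|w|}$ for all but finitely many $w\in\W$.
\end{defn}

By $(\dag)$, replacing $\lambda_A$ by $\Lambda_A$ gives the same notion.

\begin{prop}\label{prop:rec}
Let $\W$ be a language in which $\Lambda_A(w)\to\infty$ as $|w|\to\infty$. Suppose that there are $R,\kappa>0$ and words $w_j\in\W$ of lengths $n_j\to\infty$ such that at least $\kappa n_j$ prefixes $\phi$ of $w_j$ satisfy $d(o,\phi o)\le R$. Then some vertex of $\FF$ is fixed by infinitely many words of $\W$.
\end{prop}

\begin{proof}
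On the compact metrizable space $\Sigma^\Z\times\CVNbar$ consider the homeomorphism
\[
\theta\bigl((s_i)_i,[T]\bigr)=\bigl((s_{i+1})_i,\ s_1^{-1}[T]\bigr).
\]
Choose a sequence $\mathbf s_j\in\Sigma^\Z$ that reads $w_j$ in positions $1,\dots,n_j$. Let $\mu_j$ be the average of the Dirac masses at the points $\theta^i(\mathbf s_j,[T_A])$, for $0\le i\le n_j$. The second coordinates of these points are the trees $\phi^{-1}[T_A]$, where $\phi$ runs over the prefixes of $w_j$. After passing to a subsequence, the $\mu_j$ converge weakly to a $\theta$-invariant probability measure $\mu$. We make three observations about $\mu$.

First, for $\mu$-almost every point all finite subwords of the first coordinate lie in $\W$. Indeed, the condition that a given word outside $\W$ occurs at a given position defines an open set of $\mu_j$-measure $O(1/n_j)$.

Second, let $Y$ be the closure in $\CVNbar$ of $\{\psi[T_A]: d(o,\psi o)\le R\}$. Since $d(o,\phi^{-1}o)=d(o,\phi o)$ and $Y$ is closed,
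\[
\mu(\Sigma^\Z\times Y)\ge\limsup_j\mu_j(\Sigma^\Z\times Y)\ge\kappa.
\]

Third, $\mu(\Sigma^\Z\times\CVN)=0$. To see this, let $U$ be an open subset of $\CVN$ with compact closure in $\CVN$. If $\phi^{-1}[T_A]\in U$, then $\Lambda_A(\phi)$ is bounded in terms of $U$. So this happens for a bounded number of prefixes of $w_j$. The set $U$ is open in $\CVNbar$, and therefore $\mu(\Sigma^\Z\times U)=0$. Countably many such sets cover $\CVN$.

By Proposition~\ref{prop:bdry}(1) no tree in $Y\cap\partial\CVN$ is arational. The map $\Theta$ of Proposition~\ref{prop:bdry}(2) takes countably many values. So there is a non-empty finite set $\mathcal H$ of vertices of $\FF$ such that the set
\[
\Omega=\{(\mathbf s,[T]):\ \text{all finite subwords of }\mathbf s\text{ lie in }\W,\ \ \Theta([T])=\mathcal H\}
\]
has positive measure. By Poincar\'e recurrence some point $((s_i)_i,[T])\in\Omega$ returns to $\Omega$ at infinitely many times $i\ge1$. Put $\psi_i=s_1\cdots s_i$. Equivariance of $\Theta$ gives $\psi_i^{-1}\mathcal H=\mathcal H$ at each return time.

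Fix $H_0\in\mathcal H$. There is $H\in\mathcal H$ such that $\psi_i^{-1}H_0=H$ for infinitely many $i$. For any two such times $i<j$, the word $s_{i+1}\cdots s_j=\psi_i^{-1}\psi_j$ lies in $\W$ and fixes $H$.
\end{proof}

\begin{thm}\label{thm:dich}
For an expanding language $\W$ exactly one of the following holds:
\begin{enumerate}
\item[(a)] There is $c'>0$ such that $d(o,wo)\ge c'|w|$ for all but finitely many $w\in\W$.
\item[(b)] Some vertex of $\FF$ is fixed by infinitely many words of $\W$.
\end{enumerate}
\end{thm}

\begin{proof}
A word fixing $H$ moves $o$ by at most $2d(o,H)$, so (a) and (b) exclude each other. Assume that (b) fails. Let $D,\kappa$ be the constants of Proposition~\ref{prop:dens}, which applies to all sufficiently long words of $\W$.

If such a word $w$ satisfies $d(o,wo)\le2D$, then at least $\kappa|w|$ of its prefixes move $o$ by at most $3D$. By Proposition~\ref{prop:rec} there is therefore $n_0$ such that
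\[
w\in\W,\quad d(o,wo)\le2D\quad\Longrightarrow\quad|w|<n_0.
\]

Now let $w\in\W$ be any sufficiently long word, with prefixes $\phi_i$. Suppose that $\phi_io$ and $\phi_jo$, with $i<j$, are within $D$ of the same vertex. Then the subword $\phi_i^{-1}\phi_j$ moves $o$ by at most $2D$, so $j-i<n_0$. Thus each vertex of $[o,wo]$ is within $D$ of $\phi_io$ for at most $n_0$ indices $i$. Proposition~\ref{prop:dens} gives
\[
\kappa|w|\le n_0\bigl(d(o,wo)+1\bigr),
\]
and (a) follows.
\end{proof}

\section{Convex cocompactness and hyperbolic extensions}\label{sec:cc}

We now derive the results stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $d_L(\gamma'T_A,\gamma T_A)=\log\Lambda_A(\gamma^{-1}\gamma')$, and $\log\Lambda_A$ is subadditive. So the orbit map to Outer space is a quasi-isometric embedding exactly when $\log\Lambda_A(\gamma)\ge c|\gamma|-C$ for some $c,C>0$ and all $\gamma\in\Gamma$. By $(\dag)$, conditions (2) and (3) are equivalent.

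Assume (1). Then every infinite subgroup of $\Gamma$ has unbounded orbits in $\FF$, so $\Gamma$ is purely fully irreducible. Since $\pi$ is coarsely Lipschitz, (2) follows.

Assume (3). Let $\W$ be the set of geodesic words for a finite symmetric generating set of $\Gamma$. It is an expanding language. If Theorem~\ref{thm:dich}(b) held, some vertex of $\FF$ would have infinite stabilizer in $\Gamma$. The group $\Out(F_N)$ is virtually torsion-free, so this stabilizer would contain an element of infinite order, and that element would not be fully irreducible. Hence Theorem~\ref{thm:dich}(a) holds, and this gives (1).
\end{proof}

The next lemma is the usual exponential divergence argument.

\begin{lem}\label{lem:hyp}
If $E_\Gamma$ is hyperbolic, then for every $1\ne a\in F_N$ there are $c,C>0$ such that $\log||\gamma(a)||_A\ge c|\gamma|-C$ for all $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
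Identify $F_N$ with the group of inner automorphisms, so that $gag^{-1}=g(a)$ for $g\in E_\Gamma$. Take a finite generating set of $E_\Gamma$ containing $A$, with $\delta$-hyperbolic Cayley graph, and generate $\Gamma$ by its image. The subgroup $\langle a\rangle$ is a quasi-geodesic on which $a$ acts by translation. So there are a positive power $b$ of $a$ and a constant $C'$ such that, for every $h\in E_\Gamma$, any geodesic from $h$ to $bh$ passes within $C'$ of $\langle a\rangle$.

Given $\gamma$, choose a lift $g$ such that $g(b)$ is cyclically reduced, of length $\ell=||\gamma(b)||_A$. Put $h=g^{-1}$. Then $bh=h\cdot g(b)$, so $h$ and $bh$ are joined by a path of length $\ell$ inside the coset $hF_N$. This coset is at distance at least $|\gamma|$ from $F_N$, and hence from $\langle a\rangle$. A geodesic lies within $\delta\log_2\ell+1$ of any path of length $\ell$ with the same endpoints \cite[III.H.1.6]{BH}. Therefore $|\gamma|\le C'+\delta\log_2\ell+1$. Since $\ell$ is a fixed multiple of $||\gamma(a)||_A$, the lemma follows.
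\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Let $E_\Gamma$ be hyperbolic. Then $\Gamma$ is finitely generated. For $a\in A$ we have $\Lambda_A(\gamma)\ge||\gamma(a)||_A$. So Lemma~\ref{lem:hyp} and $(\dag)$ give the growth condition in Theorem~\ref{thm:main}(3), and the first assertion follows from that theorem.

If an element of infinite order in $\Gamma$ has a periodic non-trivial conjugacy class, then $E_\Gamma$ contains $\Z^2$. So hyperbolicity of $E_\Gamma$ also implies that $\Gamma$ is purely atoroidal. The remaining implication in the second assertion is \cite[Theorem 1.1]{DT1}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
By \cite[Corollary 5.5]{KL} and submultiplicativity,
\[
\lambda(\gamma)=\lim_{n\to\infty}\Lambda_A(\gamma^n)^{1/n}\le\Lambda_A(\gamma).
\]
If $\Gamma$ is convex cocompact, apply Theorem~\ref{thm:main}(2) to the powers of $\gamma$ to obtain the stated inequality.

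For the converse we use that hyperbolic groups have the property U of \cite{DGLM}. That is, there are a finite set $U\subseteq\Gamma$ and $C>0$ such that $|\gamma|\le C\max_{u\in U}|u\gamma|_\infty+C$ for all $\gamma$. For each $u\in U$,
\[
c|u\gamma|_\infty\le\log\lambda(u\gamma)\le\log\Lambda_A(u)+\log\Lambda_A(\gamma).
\]
Hence condition (2) of Theorem~\ref{thm:main} holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:path}]
A free factor $H$ of covolume at most $V$ in $T\in\cvv$ contains a primitive element of length at most $V$. By \eqref{eq:short} we get $d(H,T)\le C_1(V+1)+1$. This proves that the condition is necessary.

For sufficiency, use cocompactness to choose $\phi_i$ such that $d_L(T_i,\phi_iT_A)$ and $d_L(\phi_iT_A,T_i)$ are at most some constant $C$. The elements $s_i=\phi_{i-1}^{-1}\phi_i$ have bounded $\Lambda_A$, so they lie in a finite set. The words $s_{i+1}\cdots s_j$ form an expanding language. If such a word fixes a vertex $H$, then $\phi_iH=\phi_jH$. The covolume of this factor in both $T_i$ and $T_j$ is at most $e^C$ times the covolume of $H$ in $T_A$. By assumption $j-i$ is then bounded in terms of $H$. So Theorem~\ref{thm:dich}(b) fails, and (a) gives a linear lower bound for $d(T_i,T_j)$. The upper bound holds because $\pi$ is coarsely Lipschitz.
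\end{proof}

\section{Open problems}

A subgroup that quasi-isometrically embeds in Outer space is undistorted in $\Out(F_N)$. A cyclic group generated by a Dehn twist shows that the converse fails in general.

\begin{prob}\label{prob:word}
Is every finitely generated, undistorted, purely fully irreducible subgroup of $\Out(F_N)$ convex cocompact?
\end{prob}

Proposition~\ref{prop:rec} applies to the geodesic language of any finitely generated subgroup. So it would suffice to prove Proposition~\ref{prop:dens} with $\log\Lambda_A(w)$ replaced by the length of $w$ in a word metric on $\Out(F_N)$.

For purely fully irreducible subgroups, Theorem~\ref{thm:main} and \cite{DT1} show that the conclusion of Lemma~\ref{lem:hyp} characterizes hyperbolicity of $E_\Gamma$. For cyclic subgroups the same is true by \cite{Br}.

\begin{prob}
Let $\Gamma\le\Out(F_N)$ be finitely generated. Suppose that $||\gamma(a)||_A$ grows exponentially in $|\gamma|$ for every $a\ne1$, with constants depending on $a$. Must $E_\Gamma$ be hyperbolic?
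\end{prob}

\end{document}
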